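\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\B{\mathbb B}
\def\H{\mathcal H}
\def\G{\mathcal G}
\def\id{\mathrm{id}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\title{Critical nonremovable sets for H\"older continuous quasiregular mappings in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n\geq2$, $\alpha\in(0,1)$ and $K\geq1$, put $d=n\frac{1+\alpha K}{1+K}$. When $n=2$, Clop and Uriarte-Tuero found compact sets with $0<\H^d(E)<\infty$ that are nonremovable for $\alpha$-H\"older continuous $K$-quasiregular mappings. We construct such sets in every dimension: for all $\alpha$ if $K\geq6^n$, and for all $K$ if $\alpha$ is close to $1$. General moduli of continuity are allowed, and it follows that the exponent $\frac n{K+1}$ conjectured by Iwaniec and Martin for bounded mappings cannot be increased when $K\geq6^n$. We also prove that the planar theorem does not extend to space without restrictions. If $n\geq3$ and $K$ is close to $1$, then every closed set with $\H^{n-1}(E)=0$ is removable for bounded $K$-quasiregular mappings. The exponent $n-1$ is optimal.
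\end{abstract}

\section{Introduction}

By a \emph{modulus of continuity} we mean a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(r)/r\to\infty$ as $r\to0$. A mapping $f:\R^n\to\R^n$ belongs to $\Lip_\omega$ if
$$|f(x)-f(y)|\leq C\,\omega(|x-y|)$$
for all $x,y$. For $\omega(r)=r^\alpha$, $0<\alpha<1$, we write $\Lip_\alpha$. A continuous mapping $f\in W^{1,n}_{loc}(\Omega,\R^n)$ is \emph{$K$-quasiregular} if
\begin{equation}\label{qr}
|Df(x)|^n\leq K\,J(x,f)
\end{equation}
almost everywhere in $\Omega$. A compact set $E$ is \emph{removable for $K$-quasiregular mappings in $\Lip_\omega$} if each $f\in\Lip_\omega$ that is $K$-quasiregular in $\R^n\setminus E$ is $K$-quasiregular in $\R^n$. The size of these sets will be measured with the index and the gauge function
\begin{equation}\label{gauge}
d=n\,\frac{1+\alpha K}{1+K},\qquad h(r)=r^{\frac n{K+1}}\,\omega(r)^{\frac{nK}{K+1}}.
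\end{equation}
Note that $h(r)=r^d$ when $\omega(r)=r^\alpha$.

In the plane, the critical index for $\Lip_\alpha$ is known. For $K=1$, Dol\v zenko \cite{Do} showed that removability is equivalent to $\H^{1+\alpha}(E)=0$. For $K>1$, Clop \cite{C} proved that $\H^d(E)=0$ implies removability, and observed that $\H^h(E)=0$ does the same for $\Lip_\omega$. He also gave nonremovable sets of every dimension larger than $d$ \cite{C2}. Clop and Uriarte-Tuero \cite{CU} then reached the critical index, with a nonremovable set such that $0<\H^d(E)<\infty$.

For $n\geq3$, sufficient conditions for removability in $\Lip_\alpha$ appear in \cite{KM} and \cite{KZ}. Sets of small positive dimension are removable for bounded $K$-quasiregular mappings (\cite{IM}, \cite{I}), and Iwaniec and Martin conjectured that $\H^{n/(K+1)}(E)=0$ is enough. In the opposite direction, Rickman \cite{Ri} built nonremovable Cantor sets in $\R^3$ of arbitrarily small dimension, with $K$ depending on the dimension. His mappings are bounded and have no continuous extension. Iwaniec and Martin \cite[Theorem 12.1]{IM} used packings by balls to produce weakly quasiregular mappings that are not quasiregular, and Hencl and Zhang \cite{HZ} recently made them continuous. Those mappings are singular on the residual set of a packing, whose dimension is at least $n-1$. We know of no earlier example at the critical index in space.

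Let $\Delta_n$ be the infimum of the Hausdorff dimensions of the sets obtained by removing a family of disjoint open balls from the closed unit cube that contains them. Then $n-1\leq\Delta_n<n$, as we recall in Section \ref{basic}. Our main result is the following.

\begin{thm}\label{main}
Let $n\geq2$, $K\geq1$, let $\omega$ be a modulus of continuity, and let $h$ be as in \eqref{gauge}. Assume one of the following:
\begin{enumerate}
\item[(a)] $n=2$ and $K>1$;
\item[(b)] $n\geq3$ and $K\geq6^n$;
\item[(c)] $h(r)=O(r^t)$ as $r\to0$, for some $t>\Delta_n$.
\end{enumerate}
Then there are a compact set $E\subset\R^n$ with $0<\H^h(E)<\infty$ and a bounded $f\in\Lip_\omega$ which is $K$-quasiregular in $\R^n\setminus E$ and is not quasiregular in $\R^n$ with any dilatation. In cases (a) and (b), $E$ is a Cantor set.
\end{thm}

Thus there are nonremovable sets for $\Lip_\alpha$ with $0<\H^d(E)<\infty$ for every $\alpha$ if $K\geq6^n$, and for every $K\geq1$ if $\alpha\geq\Delta_n/n$. Case (a) contains the theorem of \cite{CU} for $K>1$, and shows that Clop's condition is sharp for every modulus of continuity. Taking $\omega(r)=1/\log(1/r)$ near $0$ in case (b), we get a Cantor set of dimension exactly $\frac n{K+1}$ that is nonremovable for bounded continuous $K$-quasiregular mappings. If the linear dilatation is used in place of \eqref{qr}, then $6^n$ can be replaced by $36$ in all dimensions (Remark \ref{linear}).

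It is natural to ask whether the theorem of \cite{CU} holds for all $n$, $K$ and $\alpha$. It does not.

\begin{thm}\label{small}
For each $n\geq3$ there is $K_0=K_0(n)>1$ with the following property. Let $K\leq K_0$, let $\Omega\subset\R^n$ be open, and let $E$ be closed in $\Omega$ with $\H^{n-1}(E)=0$. Then every bounded $K$-quasiregular mapping $f:\Omega\setminus E\to\R^n$ has a $K$-quasiregular extension to $\Omega$.
\end{thm}

If $\alpha<1-\frac2n$ then $d<n-1$, so for $K\leq K_0$ all compact sets of finite $\H^d$ measure are removable. A sphere is not removable for bounded mappings, since they may be different constants on its two sides. Hence the critical dimension for bounded mappings is exactly $n-1$ when $K\leq K_0$, well above $\frac n{K+1}$, while it is at most $\frac n{K+1}$ when $K\geq6^n$. We do not determine it for $K_0<K<6^n$, and we do not address the Iwaniec--Martin conjecture itself for $K>K_0$.

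The mapping in \cite{CU} is a Cauchy transform composed with a quasiconformal mapping, and this factorization is not available in space. We build $f$ directly. In a ball where the current mapping is a reflection, we pack finitely many small balls and insert in them the truncated radial maps of \cite{IM} and \cite{HZ}. As in the construction of Uriarte-Tuero \cite{Ur} used in \cite{CU}, the radii are chosen to turn Hausdorff sums into sums of volumes. Case (c) needs only these ideas, with infinite packings. The new step is to fill the gap between finitely many balls with a quasiregular mapping, at a cost proportional to the volume of the gap.

Theorem \ref{small} follows from a version of Reshetnyak's stability theorem for mappings with a small jump set. Its linear part uses random segments, in the spirit of the Korn--Poincar\'e inequality of Chambolle, Conti and Francfort \cite{CCF}. We also use an extension of Whitney type, as in Tukia and V\"ais\"al\"a \cite{TV}, and an induction on densities reminiscent of the extrapolation of Carleson measures in \cite{LM}.

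Throughout, $C$ is a constant that may change at each occurrence, $|A|$ is the volume of a set or the operator norm of a matrix, and $\B$ is the open unit ball. We write $r(B)$ for the radius of a ball, $\ell(Q)$ for the side of a cube, and $\lambda B$, $\lambda Q$ for concentric dilates. The reflection $(x_1,\dots,x_{n-1},-x_n)$ is denoted by $\rho(x)$.

Section \ref{basic} contains the construction of $E$ and $f$, and Section \ref{calc} the estimates for them. Section \ref{rigid}, which is independent of these two, deals with small dilatations. Both theorems are proved in Section \ref{proofs}.

\section{The basic construction}\label{basic}

We normalize $\omega(1)=1$ and put $p=\frac{nK}{K+1}$, so that $h(r)=r^n(\omega(r)/r)^p$. We begin by filling the gap.

\begin{lemma}\label{fill}
Assume (a) or (b). There is $L=L(n,K)$ with the following property. Let $G$ be obtained from $\B$ by removing finitely many disjoint closed balls contained in $\B$. Then there are an $L$-Lipschitz mapping $\Psi:\R^n\to\R^n$ and finitely many disjoint closed balls in $G$ such that $\Psi=\rho$ outside $G$, $\Psi$ is a sense-reversing similarity on each of these balls, and $\Psi$ is $K$-quasiregular in the rest of $G$.
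\end{lemma}

\begin{proof}
Let $\delta>0$ be very small compared with the radii of the spheres in $\partial G$ and with their mutual distances.

\medskip\noindent{\bf Case (b).} Let $X$ be a maximal $2\delta$-separated subset of $\{x\in G:\dist(x,\partial G)\geq\delta\}$. For $a\in X$ put
$$V_a=\{x\in\overline G:|x-a|\leq|x-a'|\text{ for all }a'\in X\}.$$
These cells cover $\overline G$ and have disjoint interiors. Moreover $\overline B(a,\delta)\subset V_a\subset\overline B(a,3\delta)$.

Each $V_a$ is star-shaped with respect to every $y\in\overline B(a,0.99\delta)$. Indeed, $V_a$ is a convex set minus at most one open ball $B(b,R)$, and $|y-b|\geq R+0.01\delta$. If a segment $[x,y]$ with $x\in V_a$ met this ball, its point closest to $b$ would be an interior point of the segment. This would give $|y-b|^2\leq R^2+(4\delta)^2$, which is false for $\delta<R/800$.

Fix $a$ and take it as the origin. Let $q(x)=\inf\{t>0:x/t\in V_a\}$. By star-shapedness, $q(x+y)\leq q(x)+|y|/(0.99\delta)$. Hence
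\begin{equation}\label{q}
\frac{|x|}{3\delta}\leq q(x)\leq\frac{|x|}{\delta},\qquad |x|\,|\nabla\log q(x)|\leq\frac3{0.99}\quad\text{a.e.}
\end{equation}
Let $\sigma=3^{-72}$. Let $\chi(r)$ equal $1$ for $r\geq\delta$, vanish at $r=\sigma\delta$, and be affine in $\log r$ in between. For $x\in V_a$ with $|x|\geq\sigma\delta$ define
$$g(x)=\log\frac{|x|}\delta+\chi(|x|)\log\frac{\delta\,q(x)}{|x|},\qquad\Phi(x)=e^{-2g(x)}x,$$
and put $\Phi(x)=\sigma^{-2}x$ for $|x|\leq\sigma\delta$. Then $\Phi$ is continuous, and it is the identity on $\partial V_a=\{q=1\}$.

For $|x|>\sigma\delta$ we have $D\Phi=e^{-2g}(I-2x\otimes\nabla g)$. In a suitable orthonormal basis starting with $x/|x|$, the matrix in parentheses is
$$\begin{pmatrix}-s&b\\0&1\end{pmatrix}\oplus I_{n-2},\qquad \frac{35}{36}\leq s\leq1,\qquad b^2\leq4\Big(\frac{9}{0.99^2}-1\Big)<33.$$
Here $s=2x\cdot\nabla g-1$, and $|b|$ is twice the length of the tangential part of $|x|\nabla g$. The bounds follow from \eqref{q} and $x\cdot\nabla\log q=1$. This matrix has determinant $-s$ and norm at most $\sqrt{35}$. So $\rho\circ\Phi$ satisfies \eqref{qr} with the constant $\frac{36}{35}35^{n/2}\leq6^n$. Also $|D\Phi|\leq54\sigma^{-2}$ in $V_a$. Define $\Phi$ in this way in each cell, let $\Phi=\id$ outside $G$, and put $\Psi=\rho\circ\Phi$. The required balls are $\overline B(a,\sigma\delta)$, $a\in X$.

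\medskip\noindent{\bf Case (a).} Now $\rho(z)=\bar z$. On a boundary circle $|z-b|=R$, this function agrees with $\bar b+R^2/(z-b)$. Using a cutoff, we find a smooth $F_0$ on $\overline G$ that equals these holomorphic functions within distance $2\delta$ of $\partial G$, equals $\bar z$ beyond distance $3\delta$, and has $|DF_0|$ bounded by an absolute constant. Then $g=\overline\partial F_0\in C_c^\infty(G)$. For $a$ in the lattice $\tau\mathbb Z^2$ let $c_a=\tau^2g(a)/\pi$, and set
$$e(z)=\sum_a\frac{c_a}{z-a}-\frac1\pi\int\frac{g(w)}{z-w}\,dA(w),\qquad F=F_0+\chi e.$$
Here $\chi$ is a fixed smooth function, equal to $0$ near $\partial G$ and to $1$ beyond distance $\delta$. Within distance $3\delta/2$ of $\partial G$ we have $e\to0$ in $C^1$ as $\tau\to0$, and $|F_0'|$ is close to $1$. So for small $\tau$, $F$ is $K$-quasiregular there and $|DF|\leq2$. Beyond distance $\delta$, $F$ is meromorphic.

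We claim that for $z$ in the latter region and $a$ a lattice point nearest to $z$, the function $H_a(z)=F(z)-c_a/(z-a)$ satisfies $|H_a'(z)|\leq C_0$, with $C_0$ absolute, if $\tau$ is small. We have
$$H_a'(z)=\partial F_0(z)-\frac{\tau^2}\pi\sum_{a'\neq a}\frac{g(a')}{(z-a')^2}+\frac1\pi\,\mathrm{p.v.}\!\int\frac{g(w)}{(z-w)^2}\,dA(w).$$
Replacing $z$ by $a$ changes the second term by at most $C\|g\|_\infty\sum_{m\in\mathbb Z^2\setminus0}|m|^{-3}$, and the third by $o(1)$. At $z=a$, restrict the sum and the integral to $B(a,3)$. By symmetry under rotation through a right angle, we may replace $g$ by $g-g(a)$ in both. The singularity is then $O(|w-a|^{-1})$, so the Riemann sum differs from the integral by $o(1)$, uniformly in $a$. The claim follows.

For $c_a\neq0$ let $s_a=(|c_a|/L_0)^{1/2}$, where $L_0=L_0(K)$ is large; in particular $s_a\leq\tau/8$. Define
$$\Psi(z)=\begin{cases}H_a(a)+c_as_a^{-2}\,\overline{(z-a)},&|z-a|\leq s_a,\\[1mm]
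H_a(a)+\dfrac{c_a}{z-a}+\Big(\dfrac{|z-a|}{s_a}-1\Big)(H_a(z)-H_a(a)),&s_a\leq|z-a|\leq2s_a.\end{cases}$$
Put $\Psi=F$ in the rest of $G$, and $\Psi=\rho$ outside $G$. In the annulus, the derivative of $c_a/(z-a)$ has modulus between $L_0/4$ and $L_0$, while that of the last term has norm at most $3C_0$. So $\Psi$ is $K$-quasiregular there if $L_0$ is large. Finally, $\Psi$ is continuous and $|D\Psi|\leq L_0+3C_0$.
\end{proof}

To see that $\Delta_n<n$, go through the dyadic subcubes of the unit cube by generations, and select the inscribed ball of each cube that misses the balls selected earlier. Each dyadic cube either has its inscribed ball selected or meets a larger selected ball. The residual set is therefore porous, and so has dimension less than $n$. Every residual set contains the boundary of the cube, so $\Delta_n\geq n-1$.

\begin{lemma}\label{block}
Assume (a), (b) or (c). There is $L$ such that for each $\eps>0$ there are an $L$-Lipschitz mapping $\Psi$, equal to $\rho$ outside $\B$, and a family of disjoint open balls $P\subset\B$ with radii less than $\eps$, with the following properties. On each $P$, $\Psi$ is a sense-reversing similarity of some ratio $\lambda_P$, and
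\begin{equation}\label{energy}
\Big|\sum_P\lambda_P^p\,r(P)^n-1\Big|<\eps.
\end{equation}
Let $Z=\overline\B\setminus\bigcup P$. In cases (a) and (b), the family is finite and $\Psi$ satisfies \eqref{qr} almost everywhere in $Z$. In case (c), $\H^h(Z)=0$.
\end{lemma}

\begin{proof}
In cases (a) and (b), Vitali's theorem gives finitely many disjoint closed balls in $\B$, with radii less than $\eps$, that leave a gap $G$ of arbitrarily small volume. Take $\Psi$ from Lemma \ref{fill}. The family consists of the interiors of these balls, for which $\lambda_P=1$, and of the balls given by that lemma. The latter have small radii and contribute at most $L^p|G|/|\B|$ to the sum.

In case (c), decompose $\B$ into countably many small cubes. In each of them place a copy of a packing whose residual set has dimension less than $\min(t,n)$, and take $\Psi=\rho$. Then $\H^t(Z)=|Z|=0$, and the sum in \eqref{energy} equals $1$.
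\end{proof}

We now define mappings $f_N$ and families $\G_N$ of disjoint closed \emph{generating} balls, such that
\begin{equation}\label{inv}
\text{on each }B\in\G_N,\ f_N\text{ is a sense-reversing similarity of ratio }\frac{\omega(r(B))}{r(B)}.
\end{equation}

\noindent{\bf Step 0.} Let $\G_0=\{\overline\B\}$. Put $f_0=\rho$ on $\overline\B$, and $f_0(x)=\rho(x/|x|^2)$ elsewhere.

\medskip\noindent{\bf The induction step.} Let $B\in\G_N$. On $B$ write $f_N=T\circ\rho\circ U$, where $T,U$ are sense-preserving similarities and $U(B)=\overline\B$. Take $\Psi$ from Lemma \ref{block}, with $\eps=\eps_B\leq2^{-N-2}$ to be chosen, and replace $f_N$ on $B$ by $T\circ\Psi\circ U$. Put $Z_B=U^{-1}(Z)$. The preimages under $U$ of the balls of that lemma are called \emph{protecting} balls.

On a protecting ball $P=B(a,R)$ the new mapping is a sense-reversing similarity $A_P$, of ratio $\Lambda_P\leq L\,\omega(r(B))/r(B)$. Define $r$ by
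\begin{equation}\label{choice}
h(r)=\Lambda_P^p\,R^n,\qquad\text{that is,}\qquad\Lambda_P\Big(\frac Rr\Big)^{1+\frac1K}=\frac{\omega(r)}r.
\end{equation}
Since $h(r)/r^n\to\infty$ as $r\to0$, we can take $\eps_B$ so small that, for all these $P$,
\begin{equation}\label{lac}
r\leq\frac R2,\qquad\omega(r)\leq\frac12\,\omega(r(B)),\qquad\frac{\omega(r)}r\geq2\,\frac{\omega(r(B))}{r(B)}.
\end{equation}
We call $B'=\overline B(a,r)$ a \emph{child} of $B$, and write $P(B')=P$. On $P$ we replace $A_P$ by $A_P\circ\varphi_P$, where
$$\varphi_P(x)=a+\Big(\frac R{\max(|x-a|,r)}\Big)^{1+\frac1K}(x-a).$$
This does not change the values on $\partial P$. In $P\setminus B'$ the matrix $D\varphi_P$ is symmetric, with eigenvalues a positive multiple of $(-\frac1K,1,\dots,1)$. So $A_P\circ\varphi_P$ is $K$-quasiregular there.

Let $f_{N+1}$ be the result of all these replacements, and let $\G_{N+1}$ be the family of all children. Then \eqref{inv} holds by \eqref{choice}. By \eqref{energy} and \eqref{choice},
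\begin{equation}\label{sum}
\Big|\sum_{B'\text{ child of }B}h(r(B'))-h(r(B))\Big|\leq2^{-N-2}h(r(B)),\qquad B\in\G_N.
\end{equation}

Finally, let $E_0=\bigcap_N\bigcup_{B\in\G_N}B$. In cases (a) and (b) put $E=E_0$. Every generating ball has finitely many children, and at least two, so $E$ is a Cantor set. In case (c) put $E=E_0\cup\bigcup_BZ_B$. Then $\R^n\setminus E$ is the union of $\R^n\setminus\overline\B$ and of the open annuli $P(B)\setminus B$, so $E$ is again compact.

\section{The modulus of continuity of $f$ and the measure of $E$}\label{calc}

\begin{lemma}\label{modulus}
The mappings $f_N$ converge uniformly to a bounded $f\in\Lip_\omega$.
\end{lemma}

\begin{proof}
A generating ball $B$ of radius $r$ is involved in two replacements. The first adds $A_P\circ\varphi_P-A_P$ on $P=P(B)$, and the second adds $T\circ\Psi\circ U-T\circ\rho\circ U$ on $B$. For $B=\overline\B$ only the second occurs, and we put $P(B)=\B$. Both increments vanish outside $P(B)$, are bounded by $C\omega(r)$, and have Lipschitz constant at most $C\omega(r)/r$. Protecting balls of the same generation are disjoint, and $\omega(r)\leq2^{-N}$ for $B\in\G_N$. So $f_N$ converges uniformly to the bounded mapping $f=f_0+\sum_Bw_B$, where $w_B$ is the sum of the two increments.

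Let $s=|x-y|$. Only those $B$ with $x\in P(B)$ or $y\in P(B)$ contribute to $f(x)-f(y)$, and they form two nested chains. Along a chain with radii $r_0>r_1>\cdots$, \eqref{lac} and the concavity of $\omega$ give
$$\sum|w_B(x)-w_B(y)|\leq C\sum_{r_k\geq s}\frac{\omega(r_k)}{r_k}\,s+C\sum_{r_k<s}\omega(r_k)\leq C\omega(s).$$
Since $f_0$ is bounded and Lipschitz, it also belongs to $\Lip_\omega$.
\end{proof}

\begin{lemma}\label{measure}
We have $0<\H^h(E)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{sum}, the sums $\sum_{B\in\G_N}h(r(B))$ are bounded, so $\H^h(E_0)<\infty$. In case (c) the countably many sets $Z_B$ are $\H^h$-null.

For the lower bound, give $\overline\B$ mass $1$, and divide the mass of each generating ball among its children $B'$ in proportion to $h(r(B'))$. This defines a probability measure $\nu$ on $E_0$, and \eqref{sum} gives $\nu(B)\leq Ch(r(B))$ for all generating balls. It suffices to show that $\nu(D)\leq Ch(s)$ for every ball $D$ of radius $s$.

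If $D$ meets at most one generating ball of each generation, then $\nu(D)=0$. Otherwise, consider the first generation in which it meets two or more. These are children of a single ball $B$. If $s\geq r(B)$, then $\nu(D)\leq\nu(B)\leq Ch(s)$. Suppose $s<r(B)$. If $D$ meets a child $B'$, it contains a point of $\frac12\overline{P(B')}$ and a point outside $P(B')$. Hence $r(P(B'))\leq4s$ and $P(B')\subset9D$. These protecting balls are disjoint, so by \eqref{choice} and concavity,
$$\nu(D)\leq C\sum_{P\subset9D}\Lambda_P^p\,r(P)^n\leq C\Big(\frac{\omega(r(B))}{r(B)}\Big)^ps^n\leq Ch(s),$$
where $P$ runs over the protecting balls of the children of $B$.
\end{proof}

\section{Rigidity for dilatations close to one}\label{rigid}

In this section $n\geq3$, and cubes are open with sides parallel to the axes. M\"obius transformations act on $\R^n\cup\{\infty\}$ and are always sense-preserving. Their Lie algebra consists of the \emph{conformal fields}
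$$k(x)=a+\lambda x+Ax+2(b\cdot x)x-|x|^2b,\qquad A^t=-A.$$
We use the following basic facts from \cite{Re1}: nonconstant quasiregular mappings of a domain are open, and a locally bounded sequence of $K$-quasiregular mappings has a subsequence converging locally uniformly to a $K$-quasiregular mapping.

\begin{lemma}\label{mob}
Given $R,m>0$ there are $C,\eta_0>0$ as follows. Let $T$ be a M\"obius transformation, $0<\eta\leq\eta_0$, and let $Z\subset B(0,R)$ have a projection of $\H^{n-1}$ measure at least $m$ on a coordinate hyperplane. Suppose that for each $z\in Z$ there is $z'$ with $|z'-z|\leq\eta$ and $|Tz'-z|\leq\eta$. Then $\|T-\id\|_{C^2(B(0,R))}\leq C\eta$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta_j\to0$, $Z_j$ and $T_j$ with $\|T_j-\id\|_{C^2}/\eta_j\to\infty$. We may assume that $\overline{Z_j}\to Z$ in the Hausdorff metric. Then $Z$ has a projection of measure at least $m$. The fixed points of a M\"obius transformation other than $\id$ lie in a sphere or plane of dimension $n-2$, as one sees by moving two of them to $0$ and $\infty$. So only $\id$ fixes $Z$ pointwise.

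A subsequence of $T_j$ converges to a M\"obius transformation, or converges to a constant locally uniformly off one point. For every $z\in Z$ there are $z_j'\to z$ with $T_jz_j'\to z$, so the limit is $\id$. Thus $T_j=\exp(t_jk_j)$, where the $k_j$ are conformal fields of norm one, $t_j\to0$ and $t_j/\eta_j\to\infty$. A limit $k\neq0$ of the $k_j$ vanishes on $Z$. Its flow fixes $Z$ pointwise, a contradiction.
\end{proof}

We need Reshetnyak's stability theorem \cite[Chapter 4]{Re2} in the following qualitative form. (The version for cubes follows from that for balls by a chain of balls and Lemma \ref{mob}.)
\begin{quote}
For $\eta>0$ and $0<\lambda<1$ there is $K>1$ such that each nonconstant $K$-quasiregular mapping $f$ of a cube $Q$ admits a M\"obius transformation $M$ with $|M^{-1}f-\id|\leq\eta\ell(Q)$ on $\lambda Q$.
\end{quote}

Put $\beta=2^{-n-3}$. A cube $Q$ is \emph{$(\eta,\gamma)$-rigid} for a mapping $f$ if there is a M\"obius transformation $M_Q$, its \emph{model}, such that
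$$|M_Q^{-1}f(x)-x|\leq\eta\,\ell(Q)$$
for all $x\in Q$ outside a set of volume at most $\gamma|Q|$. Two cubes $Q,Q'$ with given models are \emph{$\eta$-matched} if $|M_Q^{-1}M_{Q'}-\id|\leq\eta\ell(Q)$ on $Q$. For small $\eta$, Lemma \ref{mob} has two consequences.
\begin{enumerate}
\item[(M1)] If $Q,Q'$ are $(\eta,2\beta)$-rigid, $\ell(Q')\leq\ell(Q)$ and $|Q\cap Q'|\geq2^{-n}|Q|$, then they are $C\eta$-matched. Indeed, both approximations hold for $z$ in a set of volume $2^{-n-1}|Q|$, and we take $z'=M_{Q'}^{-1}f(z)$.
\item[(M2)] If $Q,Q'$ are $\eta$-matched and $\ell(Q)=1$, then $M_Q^{-1}M_{Q'}$ and its inverse are $C\eta$-close to $\id$ in $C^2$ on any fixed dilate of $Q$. Hence, up to constant factors, matching is symmetric and transitive among cubes of comparable sides at bounded relative distance.
\end{enumerate}

Now let $Q_0$ be a cube, $\Gamma$ a finite union of spheres, and $\mu=\H^{n-1}|_\Gamma$. Let $f$ be $K$-quasiregular and nonconstant on each component of $Q_0\setminus\Gamma$. A \emph{column} of side $\ell$ is the product of an $(n-1)$-dimensional cube of side $\ell$ and an interval in the remaining coordinate. The \emph{density} of a cube or column $Y$ of side $\ell$ is $\Theta(Y)=\mu(Y)/\ell^{n-1}$. The goal of this section is the following.

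\begin{prop}\label{jump}
There is $\kappa_0=\kappa_0(n)>0$ such that for each sufficiently small $\eta>0$ there is $K_0=K_0(n,\eta)>1$ as follows. If $K\leq K_0$, then every cube $Q\subset Q_0$ with $\Theta(Q)\leq\kappa_0$ is $(\eta,\beta)$-rigid.
\end{prop}

Let $\mathcal R(\kappa)$ be the statement that every cube in $Q_0$ of density at most $\kappa$ is $(\eta,\beta)$-rigid. We will show that $\mathcal R(\kappa)$ implies $\mathcal R(2\kappa)$. The next two lemmas raise the density at the price of a worse approximation, and the two after them serve to recover the approximation. Constants, and the meaning of ``small'', never depend on $f$, $\Gamma$, $\eta$ or $\kappa$. Assuming $\mathcal R(\kappa)$, we fix a model for each cube of density at most $\kappa$, and call a cube \emph{light} if its density is at most $\kappa/1000$.

\begin{lemma}\label{column}
Let $N,D\geq1$. Assume $\mathcal R(\kappa)$, with $\eta$ and $\kappa$ small in terms of $n,N,D$. In a column in $Q_0$ of side $\ell$, length at most $D\ell$ and density at most $N\kappa$, any two light cubes of side $\ell$ are $C\eta$-matched, where $C=C(n,N,D)$.
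\end{lemma}

\begin{proof}
If $N=1$, all cubes in the column are rigid, and (M1), (M2) apply. We assume the lemma for $N$ and every $D$, and prove it for $3N/2$. We may suppose that $\ell=1$, that the column is $Y\times(0,H)$, and that the two cubes are $A=Y\times(0,1)$ and $B=Y\times(H-1,H)$. If $H\leq2$ the case $N=1$ applies, so let $H>2$.

\medskip\noindent{\bf Step 1. Good lines.} For almost every $y\in Y$, let $Y_k$ be the dyadic subcube of $Y$ of side $\ell_k=2^{-k}$ containing $y$. Call $y$ good if $\{y\}\times[0,H]$ misses $\Gamma$ and, for all $k\geq0$,
$$\Theta(Y_k\times(0,H))\leq\tfrac74N\kappa,\quad\Theta(Y_k\times(0,1))\leq\tfrac\kappa8,\quad\Theta(Y_k\times(H-1,H))\leq\tfrac\kappa8.$$
Projections do not increase $\H^{n-1}$, and the dyadic maximal inequality holds with constant $1$. So the remaining $y$ have measure at most $\frac32N\kappa+\frac67+\frac{16}{1000}<\frac9{10}$.

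Fix a good $y$. A cube of \emph{level} $k$ is a cube $Y_k\times I$ in the column. Since $\mu$ gives no mass to hyperplanes, there is a height $t_k\in[1,H-1]$ that halves the mass of $Y_k\times(1,H-1)$. The parts of $Y_k\times(0,H)$ below and above $t_k$ both have density at most $\frac78N\kappa+\frac18\kappa\leq N\kappa$. The induction hypothesis can therefore be used within each of them.

\medskip\noindent{\bf Step 2. Two chains of cubes.} Let $J=\lceil4000N\rceil$. Over each interval of length $J\ell_k$ in $(0,H)$ there is a light cube of level $k$ containing a light cube of level $k+1$. Indeed, for one of its $J$ consecutive subintervals $I$ of length $\ell_k$,
$$\Theta(Y_k\times I)+\Theta(Y_{k+1}\times I)\leq\frac{7N\kappa}{2J}\leq\frac\kappa{1000}.$$
By (M1), the two cubes of such a pair are $C\eta$-matched.

Let $k_0$ be the least integer with $J\ell_{k_0}\leq1$. Let $m\geq k_0$ be the first index such that either $|t_{m+1}-t_m|>J\ell_m$, or $Y_{m+1}\times(0,H)$ misses $\Gamma$. It exists because $\Gamma$ is closed and misses $\{y\}\times[0,H]$. For $k_0\leq k<m$, choose a pair $A_k\supset A_k'$ as above over the interval of length $J\ell_k$ just below $\min(t_k,t_{k+1})$. Choose a pair $B_k\supset B_k'$ likewise just above $\max(t_k,t_{k+1})$. For $k=m$, choose the pairs just below and just above $t_m$.

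For $k<m$, the cubes $A_k'$ and $A_{k+1}$ lie below $t_{k+1}$, in a column of length $4J\ell_{k+1}$. By the induction hypothesis they are $C\eta$-matched, and so are $B_k'$ and $B_{k+1}$. By the choice of $m$, the column $Y_{m+1}\times(t_m-J\ell_m,t_m+J\ell_m)$ has density at most $N\kappa$. So $A_m'$ and $B_m'$ are $C\eta$-matched as well.

There is also a light cube of level $k_0$ inside $A$. It is $C\eta$-matched with $A_{k_0}$ by the induction hypothesis, used with $2^{k_0}D$. It is $C\eta$-matched with $A$ through nested cubes of levels $k_0,\dots,0$, all of density at most $\kappa/8$. The same holds for $B$. Thus consecutive cubes in the list
$$A,\ A_{k_0},\dots,A_m,\ B_m,\dots,B_{k_0},\ B$$
are $C\eta$-matched, with $C$ independent of $m$ and $y$.

\medskip\noindent{\bf Step 3. Conclusion.} Let $z=(y,t_m)$ and $w=M_{A_m}(z)$. Since $|t_k-t_m|\leq2J\ell_k$ for $k_0\leq k\leq m$, the cubes $A_k,B_k$ lie within $C\ell_k$ of $z$. By (M2) and downward induction on $k$, the points $M_{A_k}^{-1}(w)$ and $M_{B_k}^{-1}(w)$ lie within $C\eta\sum_{i\geq k}\ell_i<\ell_k$ of $z$. Hence both $z'=M_B^{-1}(w)$ and $M_A^{-1}M_B(z')$ lie within $C\eta$ of $z$. There is such a point $z$ over every good $y$, so Lemma \ref{mob} shows that $A$ and $B$ are $C\eta$-matched.
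\end{proof}

\begin{lemma}\label{double}
Let $N\geq1$. Assume $\mathcal R(\kappa)$, with $\eta$ and $\kappa$ small in terms of $n,N$. Then every cube $Q\subset Q_0$ of density at most $N\kappa$ is $(C\eta,2\beta)$-rigid, where $C=C(n,N)$.
\end{lemma}

\begin{proof}
Divide $Q$ into $m^n$ equal cubes. Their mean density is at most $N\kappa/m$. The columns of $m$ cubes in a given direction have mean density at most $N\kappa$. Choose two small cubes independently at random, and join them by changing one coordinate at a time. This involves $n+1$ corner cubes and $n$ columns, each uniformly distributed. The probability that one of these cubes is not light, or that one of these columns has density above $N_1\kappa$, is at most
$$1000(n+1)N/m+nN/N_1.$$
Choose $m$ and $N_1$ to make this less than $\beta$. By Lemma \ref{column}, some light cube is $C\eta$-matched with light cubes filling a proportion $1-\beta$ of $Q$. Its model serves as a model for $Q$.
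\end{proof}

\begin{lemma}\label{extend}
Let $Q$ be a unit cube, $\emptyset\neq G\subset Q$, and let $\phi$ be a continuous mapping from an open subset $O\subset Q$ of full measure to $\R^n\cup\{\infty\}$. Suppose that every cube in $Q$ that meets $G$ is $(\eta,2\beta)$-rigid for $\phi$, and that $M_Q=\id$. If $\eta$ is small, there is a $(1+C\eta)$-quasiregular $F:\R^n\to\R^n$ with $F=\phi$ on $G\cap O$ and
\begin{equation}\label{close}
\|F-\id\|_{L^\infty(\R^n)}+\|DF-I\|_{L^2(Q)}\leq C\eta.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in G$ and $r<1$, let $M_{x,r}$ be the model of a cube of side $r$ that contains $x$ and lies in $Q$. For $r\geq1$ let $M_{x,r}=M_Q=\id$. Let
\begin{equation}\label{near}
x,y\in G,\qquad|x-y|\leq10r,\qquad r/2\leq s\leq2r.
\end{equation}
The two corresponding cubes lie in a subcube of $Q$ of comparable size, and are joined to it by boundedly many nested cubes meeting $G$. By (M1) and (M2), $T=M_{x,r}^{-1}M_{y,s}$ satisfies
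\begin{equation}\label{T}
r^{-1}|T-\id|+|DT-I|+r|D^2T|\leq C\eta\quad\text{on }B(x,10nr).
\end{equation}
Put $\tau(r)=r/|x-M_{x,r}^{-1}(\infty)|$, which vanishes for $r\geq1$. Every M\"obius transformation satisfies $|\nabla\log|DM|(z)|=2/|z-M^{-1}(\infty)|$. So \eqref{T} and the chain rule give $\tau(r/2)\leq\frac34\tau(r)+C\eta$ as long as $\tau(r)\leq1$. Hence $\tau\leq C\eta$ at all scales. With $\lambda_{x,r}=|DM_{x,r}(x)|$, it follows that under \eqref{near},
\begin{equation}\label{coh}
r^{-1}|M_{y,s}-M_{x,r}|+|DM_{y,s}-DM_{x,r}(x)|\leq C\eta\lambda_{x,r}\quad\text{on }B(x,10nr).
\end{equation}
In particular $\lambda_{x,r/2}\leq(1+C\eta)\lambda_{x,r}$, so $r\lambda_{x,r}\leq Cr^{1/2}$ for $r\leq2$. Summing \eqref{coh} over dyadic scales gives $|M_{x,r}-\id|\leq C\eta$ on $B(x,10nr)$.

For $\eps>0$, take a Whitney partition of unity $\psi_i$ on $\R^n$, subordinate to balls $B(z_i,r_i/10)$ of bounded overlap, where $r_i=\dist(z_i,G)+\eps$ and $|\nabla\psi_i|\leq C/r_i$. Choose $x_i\in G$ with $|x_i-z_i|\leq r_i$, and put
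$$F_\eps=\sum_i\psi_i\,M_{x_i,r_i}.$$
Then $|F_\eps-\id|\leq C\eta$. By \eqref{coh}, on the support of $\psi_i$ the matrix $DF_\eps$ differs from the conformal matrix $DM_{x_i,r_i}(x_i)$ by at most $C\eta\lambda_{x_i,r_i}$. So $F_\eps$ is $(1+C\eta)$-quasiregular. Let $F$ be a limit along a sequence $\eps\to0$. For $x\in G$, rigidity provides $x'$ with $|x'-x|\leq C\eps$ such that $\phi(x')$ is within $C\eps^{1/2}$ of $M_{x,\eps}(x)$. By \eqref{coh}, so is $F_\eps(x)$. Thus $F=\phi$ on $G\cap O$.

It remains to estimate $X=DF-I$. Write $\|A\|^2=\frac1n\tr A^tA$. The singular values of $DF$ have ratios at most $1+C\eta$, so $\|DF\|^n\leq(1+C\eta^2)\det DF$. On the other hand, with $c=c(n)>0$,
$$\|I+X\|^n\geq1+\tr X+c(|X|^2+|X|^n),\qquad\det(I+X)=1+\tr X+\sum_{k=2}^n\sigma_k(X),$$
where $\sigma_k$ is the sum of the principal minors of order $k$. For small $\eta$ we obtain
\begin{equation}\label{cacc}
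\frac c2\,(|X|^2+|X|^n)\leq C\eta^2+\sum_{k=2}^n\sigma_k(X).
\end{equation}
Let $0\leq\psi\in C_c^\infty(2Q)$ equal $1$ on $Q$. Minors are divergences, so integration by parts and Young's inequality give
$$\Big|\int\psi^n\sigma_k(X)\Big|\leq C\eta\int\psi^{n-1}|X|^{k-1}\leq\frac c{4n}\int\psi^n|X|^k+C\eta^k.$$
Multiplying \eqref{cacc} by $\psi^n$ and integrating, we get \eqref{close}.
\end{proof}

For a vector field $u$, let
$$Su=\tfrac12(Du+Du^t)-\tfrac1n(\operatorname{div}u)\,I,\qquad Wu=\tfrac12(Du-Du^t).$$
We regard $Wu$ as taking values in $\Lambda^2\R^n$. Conformal fields satisfy $Sk=0$, and every mapping $a+b\wedge x$ with $a\in\Lambda^2\R^n$, $b\in\R^n$ equals $Wk$ for some conformal field $k$.

\begin{lemma}\label{lin}
Let $Q$ be a unit cube and $u\in W^{1,2}(Q,\R^n)$. Suppose that $Su$ is bounded and vanishes almost everywhere outside a union of balls $B_i=B(a_i,r_i)$, where $\sum r_i^{n-1}\leq c$ and $c$ is small in terms of $n$. Then $u$ agrees with a conformal field outside a set of volume $C(n)\sqrt c$.
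\end{lemma}

\begin{proof}
We use two standard facts about independent uniform points $x,y$ of a cube $R$. The segment $[x,y]$ meets a given ball of radius $r$ with probability at most $C(r/\ell(R))^{n-1}$. For $g\geq0$, the mean of $\int_{[x,y]}g\,ds$ is at most $C\ell(R)^{1-n}\int_Rg$.

\medskip\noindent{\bf Step 1.} Let $k\in\{1,2\}$ and let $U:R\to\Lambda^k\R^n$ be measurable. Call $x,y$ related if $(U(x)-U(y))\wedge(x-y)=0$. \emph{If this has probability at least $1-\eps$, then $U(x)=a+b\wedge x$ on a proportion $1-C\eps$ of $R$, for some $a\in\Lambda^k\R^n$, $b\in\Lambda^{k-1}\R^n$.}

We may assume $\eps$ small. By Fubini's theorem there are affinely independent, pairwise related points $x_0,\dots,x_n$ such that a proportion $1-C\eps$ of the points of $R$ are related to all of them. Let $l$ be the linear part of the affine mapping that agrees with $U$ at the $x_i$. The quadratic mapping $e\mapsto l(e)\wedge e$ vanishes at the vectors $e_i=x_i-x_0$ and $e_i-e_j$, hence identically. If $k=1$, then $l$ is a multiple of the identity. If $k=2$, write $l(e_i)=\sum_{j\neq i}b_{ij}\,e_j\wedge e_i$. The relations $l(e_i)\wedge e_m+l(e_m)\wedge e_i=0$ show that $b_{ij}$ does not depend on $i$. In both cases $l(e)=b\wedge e$. Subtracting the affine mapping does not affect which points are related, so we may assume $U(x_i)=0$. If $x$ is related to all the $x_i$, then $U(x)\wedge e=0$ for all $e$. As $k<n$, this forces $U(x)=0$.

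\medskip\noindent{\bf Step 2.} Let $G=Q\setminus\bigcup2B_i$, and let $u_\eps$ be a mollification of $u$ at scale $\eps$. For orthonormal $\xi,v,w$, direct differentiation gives
$$\partial_\xi\langle Wu_\eps\,v,w\rangle=\partial_v\langle Su_\eps\,\xi,w\rangle-\partial_w\langle Su_\eps\,\xi,v\rangle.$$
Only balls with $r_i\leq\eps$ affect $Su_\eps$ on $G$. So for each $\lambda<1$, as $\eps\to0$,
$$\int_{G\cap\lambda Q}|\nabla Su_\eps|\leq\frac C\eps\,\|Su\|_\infty\sum_{r_i\leq\eps}r_i^n\leq C\|Su\|_\infty\sum_{r_i\leq\eps}r_i^{n-1}\longrightarrow0.$$
Integrate the identity along segments with direction $\xi$, and pass to a subsequence. We find that
\begin{equation}\label{slice}
(Wu(x)-Wu(y))\wedge(x-y)=0\quad\text{for almost all }(x,y)\text{ with }[x,y]\subset G.
\end{equation}

\noindent{\bf Step 3.} Let $\nu=\sum r_i^{n-1}\delta_{a_i}$, and let $G_1$ be the set of $z\in Q\setminus\bigcup3B_i$ such that $\nu(B(z,r))\leq\sqrt c\,r^{n-1}$ for all $r>0$. By the Vitali covering lemma, $Q\setminus G_1$ is covered by balls whose radii satisfy $\sum r^{n-1}\leq C\sqrt c$.

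Let $z\in G_1$, and let $R\subset Q$ be a cube containing $z$. If $2B_i$ meets $R$, then $|a_i-z|\leq3\diam R$. So a random segment in $R$ lies in $G$ with probability at least $1-C\sqrt c$. By \eqref{slice} and Step 1, $Wu=a_R+b_R\wedge x$ on a proportion $1-C\sqrt c$ of $R$. For nested cubes containing $z$ whose sides have ratio at most $2$, these affine mappings agree on a set of positive volume, hence coincide. So all of them equal $a_Q+b_Q\wedge x$. By Lebesgue's density theorem, $Wu=a_Q+b_Q\wedge x$ almost everywhere in $G_1$.

After subtracting a conformal field, we have $Su=Wu=0$ almost everywhere in $G_1$, so $Du$ is a multiple of $I$ there. Hence $(u(x)-u(y))\wedge(x-y)=0$ for almost all pairs with $[x,y]\subset G_1$. These pairs have probability at least $1-C\sqrt c$, and Step 1 with $k=1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jump}]
Fix $c=c(n)$ so small that the exceptional set in Lemma \ref{lin}, and any union of balls with $\sum r_i^{n-1}\leq c$, both have volume at most $\beta/4$. We show that if $\eta$ and $\kappa$ are small in terms of $n$, and $K\leq1+\eta^2$, then $\mathcal R(\kappa)$ implies $\mathcal R(2\kappa)$.

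Let $\Theta(Q)\leq2\kappa$, and normalize $Q=(0,1)^n$. By the Vitali covering lemma, the subcubes of $Q$ of density above $N\kappa$ are covered by balls $B_i$, centered in $Q$, with $\sum r_i^{n-1}\leq C/N$. Fix $N=N(n)$ so that this is at most $c$. Let $V=\bigcup B_i$ and $G=Q\setminus V$. By Lemma \ref{double}, each subcube of $Q$ that meets $G$ is $(C\eta,2\beta)$-rigid. Apply Lemma \ref{extend} to $\phi=M_Q^{-1}f$. The resulting $F$ is $(1+C\eta)$-quasiregular and satisfies \eqref{close}. Since $F=\phi$ almost everywhere in $G$, it satisfies \eqref{qr} with the constant $1+\eta^2$ almost everywhere in $G$.

Put $u=(F-\id)/\eta$. If $A=I+X$ satisfies $|A|^n\leq K'\det A$ with $K'\leq2$, then the trace-free part of $A^tA=I+X+X^t+X^tX$ has norm at most $2(K'-1)|A|^2$. Therefore, with $C=C(n)$,
\begin{equation}\label{strain}
\|u\|_{L^\infty(Q)}+\|Du\|_{L^2(Q)}\leq C,\qquad|Su|\leq C\,\mathbf 1_V+C\eta\,(1+|Du|^2).
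\end{equation}
We claim that for small $\eta$, \eqref{strain} implies that $Q$ is $(\eta,\beta/2)$-rigid for $F=\id+\eta u$. As $|V|\leq\beta/4$, it then follows that $Q$ is $(\eta,\beta)$-rigid for $f$.

If the claim fails, there are counterexamples $u_j$, $V_j=\bigcup_iB_{i,j}$ with $\eta_j\to0$. We may assume that $u_j\to u$ weakly in $W^{1,2}(Q)$ and strongly in $L^2(Q)$. Order each family of balls by decreasing radius, allowing radius zero. Along a diagonal subsequence, the centers and radii of $B_{i,j}$ converge for each $i$ to those of a ball $B_{i,\infty}$, and $\sum r_{i,\infty}^{n-1}\leq c$. Since
$$\sum_{i>m}r_{i,j}^n\leq c\,(c/m)^{1/(n-1)},$$
we have $\mathbf 1_{V_j}\to\mathbf 1_{V_\infty}$ in $L^1$, where $V_\infty=\bigcup B_{i,\infty}$. By \eqref{strain} and weak lower semicontinuity, $|Su|\leq C\,\mathbf 1_{V_\infty}$. Lemma \ref{lin} gives a conformal field $k$ with $u=k$ outside a set of volume $\beta/4$. Now
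$$\exp(-\eta_jk)\circ(\id+\eta_ju_j)-\id=\eta_j(u_j-k)+O(\eta_j^2)\quad\text{on }Q.$$
For large $j$ this is at most $\eta_j$ outside a set of volume $\beta/2$, a contradiction. So $\mathcal R(\kappa)$ implies $\mathcal R(2\kappa)$ for all $\kappa\leq\kappa_0(n)$.

It remains to start the induction. Let $\lambda^{2n}=1-\beta$. If $Q\subset Q_0$ and $\lambda Q$ meets $\Gamma$, then $\Theta(Q)$ is at least a positive number depending on $\Gamma$ and $Q_0$. Take $\kappa$ below that number. Then for each cube of density at most $\kappa$, $f$ is quasiregular and nonconstant in $\lambda Q$. If $K_0\leq1+\eta^2$ is close enough to $1$, in terms of $n$ and $\eta$ only, Reshetnyak's theorem gives the required approximation on $\lambda^2Q$. So $\mathcal R(\kappa)$ holds, and finitely many doublings give $\mathcal R(\kappa_0)$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{small}}\label{proofs}

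\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be the set of Section \ref{basic} and $f=\lim f_N$. By Lemmas \ref{modulus} and \ref{measure}, $f$ is bounded, $f\in\Lip_\omega$ and $0<\H^h(E)<\infty$.

In cases (a) and (b), $f$ agrees with the Lipschitz mapping $f_N$ outside the finitely many closed balls of $\G_N$, and $f_N$ satisfies \eqref{qr} almost everywhere there. In case (c), $f=f_0$ outside $\overline\B$, and $f=A_P\circ\varphi_P$ on each annulus $P(B)\setminus B$. In all cases, then, $f$ is $K$-quasiregular in $\R^n\setminus E$. If $f$ were quasiregular in $\R^n$, the boundary values $f=\rho$ on $\partial\B$ would give $\int_\B J(x,f)\,dx=-|\B|$, contradicting $J(x,f)\geq0$.
\end{proof}

\begin{remark}\label{linear}
The linear dilatation is the ratio of the largest to the smallest singular value of the differential. It equals $K$ for the radial maps $\varphi_P$. For the mapping in case (b) of Lemma \ref{fill} it is at most $35/s\leq36$. So for all $n\geq3$ and $K\geq36$, Theorem \ref{main} holds with $f$ quasiregular of linear dilatation at most $K$ in $\R^n\setminus E$.
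\end{remark}

\begin{proof}[Proof of Theorem \ref{small}]
Fix $\eta=\eta(n)$ small enough for Proposition \ref{jump} and Lemma \ref{extend}, and let $K_0=K_0(n,\eta)$. It suffices to extend $f$ to each cube $Q_0$ with $\overline{Q_0}\subset\Omega$, and we may take $\ell(Q_0)=1$. Since $\H^{n-1}(E)=0$, the set $Q_0\setminus E$ is connected. We may assume that $f$ is not constant there, and then it is not constant on any open subset.

Let $Q\subset Q_0$ be a cube. Cover $E\cap\overline{Q_0}$ by finitely many open balls of total surface area at most $\kappa_0\ell(Q)^{n-1}$ and total volume at most $\beta|Q|$. Let $\Gamma$ be the union of their boundaries. Proposition \ref{jump} applies to the mapping equal to $\id$ in these balls and to $f$ elsewhere. It follows that $Q$ is $(\eta,2\beta)$-rigid for $f$.

This holds for every $Q\subset Q_0$. By Lemma \ref{extend} with $G=Q_0$, we have $f=M_{Q_0}\circ F$ on $Q_0\setminus E$, where $F$ is quasiregular in $\R^n$. Since $f$ is bounded and $Q_0\setminus E$ is dense in $Q_0$, the set $F(Q_0)$ omits the pole of $M_{Q_0}$. Thus $M_{Q_0}\circ F$ is a quasiregular extension of $f$ to $Q_0$. It is $K$-quasiregular because $|E|=0$.
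\end{proof}

\end{document}
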